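# Quadratic differentials and special Lagrangians in compact Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smoothing of a compact Calabi–Yau threefold with a curve of $A_1$ singularities determines a quadratic differential on that curve. We prove that its finite-length trajectories give embedded special Lagrangians for the Ricci-flat metric on the smoothing. For a generic differential they account for every homology class containing a special Lagrangian cycle of small volume. In the class of a saddle connection with distinct endpoints, the special Lagrangian cycles are embedded spheres, and their number is the Donaldson–Thomas invariant.

## 1. Introduction

In this paper we decide which homology classes contain special Lagrangians of small volume, for a class of compact Ricci-flat Calabi–Yau threefolds.

Bridgeland and Smith [BS] identified the finite-length trajectories of a quadratic differential with the stable objects of a CY$_3$ category. Behind their theorem is a prediction of Klemm, Lerche, Mayr, Vafa and Warner [KLMVW]: near a curve of singularities in a Calabi–Yau threefold, the light supersymmetric 3-cycles should be geodesics on that curve. The conjectures of Thomas–Yau [TY] and Joyce [J2] make the same prediction, since they match stable objects with special Lagrangians. We prove it here for curves of $A_1$ singularities.

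### 1.1. Quadratic differentials

We use the terminology of [BS]. Let $\phi$ be a holomorphic quadratic differential with simple zeroes on a compact Riemann surface $C$ of genus at least 2. Its spectral cover carries the 1-form $\psi=\sqrt\phi$. The anti-invariant first homology of this cover is denoted $\hat H(\phi)$, and integration of $\psi$ defines the period $Z\colon\hat H(\phi)\to\mathbb C$.

A *finite-length trajectory of phase $\theta$* is a saddle connection or closed geodesic $\ell$ along which $e^{-i\pi\theta}\psi$ is real. It has a class $\hat\ell\in\hat H(\phi)$ with $Z(\hat\ell)=2e^{i\pi\theta}\operatorname{length}(\ell)$. A saddle connection is *non-closed* if its endpoints are distinct. A closed one bounds a ring domain, and has the same class as the closed trajectories of that domain.

We call $\phi$ *generic* if classes with $\mathbb R$-proportional periods are proportional. This holds for almost every $\phi$.

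### 1.2. Smoothing a curve of singularities

Let $\mathcal X\subset\mathbb P^n\times\Delta$ be a flat family of threefolds over a disc, with smooth fibres $X_\epsilon$ for $\epsilon\neq0$. We assume that the relative dualizing sheaf has a generator $\Omega$. We also assume that $X_0$ is singular exactly along a smooth connected curve $C$ of genus at least 2, where it has transverse $A_1$ singularities.

Put $q(x)=x_1^2+x_2^2+x_3^2$. By the Morse lemma with parameters, near a point of $C$ we can write
$$X_\epsilon=\{q(x)=\epsilon\, h(t,\epsilon)\},\qquad \Omega=u(t,x,\epsilon)\,dt\wedge\sigma,\qquad \sigma=\frac{dx_1\wedge dx_2}{2\pi x_3}.$$
The quadric $Q_c=\{q=c\}$ contains the sphere $S_c=\sqrt c\cdot S^2$, over which $\sigma$ has integral $2\sqrt c$. Thus the leading term of the fibre integral of $\Omega$ defines a quadratic differential
$$\phi=u(t,0,0)^2\,h(t,0)\,dt^{\otimes2}$$
on $C$. We assume throughout that $\phi$ has simple zeroes, and we take $\epsilon>0$. Sweeping the spheres along paths in $C$ embeds $\hat H(\phi)$ in $H_3(X_\epsilon;\mathbb Q)$.

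Let $\omega_\epsilon$ be the Ricci-flat Kähler form in the hyperplane class. A *special Lagrangian cycle* of phase $\theta$ is a nonzero closed integral 3-current in $X_\epsilon$ calibrated by a positive multiple of $\operatorname{Re}(e^{-i\pi\theta}\Omega)$. Arbitrary singularities and multiplicities are allowed.

### 1.3. Trajectories and special Lagrangians

Our first result is an existence theorem.

**Theorem 1.1.** *Let $\ell$ be a non-closed saddle connection or a closed trajectory of $\phi$. For all small $\epsilon$ there is an embedded special Lagrangian $L_\epsilon\subset (X_\epsilon,\omega_\epsilon)$ of class $\hat\ell$, converging to $\ell$ as $\epsilon\to0$. It is diffeomorphic to $S^3$ in the first case and to $S^1\times S^2$ in the second.*

The volume of $L_\epsilon$ is asymptotic to $\sqrt\epsilon\,|Z(\hat\ell)|$. Call a nonzero class *straight* if it is a sum of classes of finite-length trajectories of one phase. Only finitely many straight classes have $|Z|$ below a given bound. Our main result is

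**Theorem 1.2.** *Assume that $\phi$ is generic. Fix $\Lambda>0$, different from $|Z(\gamma)|$ for every straight class $\gamma$. The following hold for all small $\epsilon$.*

*(a) A class in $H_3(X_\epsilon;\mathbb Q)$ contains a special Lagrangian cycle of volume less than $\Lambda\sqrt\epsilon$ if and only if it is a straight class $\gamma$ with $|Z(\gamma)|<\Lambda$.*

*(b) Suppose that such a $\gamma$ is the class of a non-closed saddle connection. Then every special Lagrangian cycle of class $\gamma$ is an embedded sphere, and there is a bijection*
$$\{\text{special Lagrangian cycles of class }\gamma\}\longleftrightarrow\{\text{saddle connections of class }\gamma\}.$$

This is a differential-geometric counterpart of [BS, Theorem 1.4]. For holomorphic differentials the relevant category and stability condition were constructed by Haiden [H]. For generic $\phi$ their Donaldson–Thomas invariants count non-closed saddle connections with weight $1$ and ring domains with weight $-2$. So (a) is an existence criterion of Thomas–Yau type. Part (b) says that in these classes the number of special Lagrangian cycles equals the Donaldson–Thomas invariant, in line with the counting proposal of [J1].

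We do not prove the full Thomas–Yau conjecture. Our results concern volumes of order $\sqrt\epsilon$, and homology classes rather than objects of the Fukaya category. We also do not classify all the cycles in the class of a ring domain.

### 1.4. Earlier work

For metrics with an exact $SO(3)$ symmetry on non-compact quadric fibrations, trajectories give special Lagrangians by a direct calculation [TY]. Our threefolds have no such symmetry.

In compact Ricci-flat manifolds, Hein and Sun [HS] constructed special Lagrangian vanishing spheres near nodes. The work closest to Theorem 1.1 is that of Chiu and Lin [CL], following ideas of Donaldson and Scaduto [DS]. They construct special Lagrangians over flat geodesics in a different degeneration, that of collapsing K3-fibred threefolds. Results of Thomas–Yau type in complex dimension two appear in [LO, St], and Li [Li3] treats Stein manifolds under technical assumptions. To our knowledge, Theorem 1.2 is the first criterion for such a family of compact Ricci-flat threefolds that gives existence, non-existence and an exact count among all integral cycles.

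We use the complete Ricci-flat metric on $\mathbb C^3$ found by Li [Li1], Conlon–Rochon [CR] and Székelyhidi [Sz]. Our approximate metric is in the spirit of [JK, Li2]. The use of Savin's theorem to pass from potentials to metrics follows [CS]. It is well known that moment maps are harmonic on special Lagrangians, and Proposition 2.1 is a variant of that fact.

### 1.5. Structure of the paper

Section 2 introduces two model spaces with $SO(3)$ symmetry, and shows that special Lagrangians lying near their vanishing spheres are invariant. Section 3 shows that these models are the blow-ups of $\omega_\epsilon$. Section 4 proves Theorem 1.1 by a continuity method. Section 5 studies arbitrary cycles of small volume. Section 6 completes the proof of Theorem 1.2 and gives examples.

We use standard facts about currents and varifolds as in [Si].

## 2. Local models

In this section we fix co-ordinates and weights, and classify the special Lagrangians which can appear as blow-ups.

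### 2.1. Charts and weights

We cover $C$ by finitely many charts of two types:
$$\text{(I)}\quad q(x)=\epsilon,\qquad\qquad \text{(II)}\quad q(x)=\epsilon t.$$
Each zero of $\phi$ is the centre of a chart of type II, and has a neighbourhood meeting no other chart. Put
$$\tau=\epsilon^{1/3},\qquad r=(|x|^2+\tau^4)^{1/4},\qquad \rho=\begin{cases}1&\text{in type I,}\\ (|t|^2+r^2)^{1/2}&\text{in type II.}\end{cases}$$
Away from $C$ take $r=\rho=1$. These weights are comparable on overlaps, and $r^4\gtrsim\epsilon\rho$ on $X_\epsilon$. A *core* is a region $r^4\le K\epsilon\rho$ with $K$ fixed.

The *reference metric* is $|dt|^2+r^{-2}|dx|^2$, patched to a fixed metric away from $C$. For a small constant $c$, its balls of radius $cr$ have bounded geometry after rescaling by $r^{-1}$. For a tensor $F$ on $X_\epsilon$, the notation $F=O(w)$ means that $|\nabla^jF|\le C_jwr^{-j}$ for all $j$. We use $o(w)$ similarly.

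Let $N$ be the part of $X_\epsilon$ in a small tubular neighbourhood of $C$. Choose a smooth projection $\varpi\colon N\to C$ with $\varpi=t+O(r^2)$ in each chart, and $\varpi=t$ near the zeroes. Its fibres retract onto 2-spheres, except over the zeroes, where they are contractible. Hence $H_3(N;\mathbb Q)=\hat H(\phi)\otimes\mathbb Q$, with classes represented by tubes of spheres over paths, and
$$\int_\gamma\Omega=\sqrt\epsilon\,\big(Z(\gamma)+o(1)\big).\tag{2.1}$$

A transverse crossing of two paths contributes $\pm2$ to the intersection number of their tubes, and also to that of their hat-homology classes. So the two intersection forms agree up to sign. The form on $\hat H(\phi)$ is non-degenerate, so $\hat H(\phi)$ injects into $H_3(X_\epsilon;\mathbb Q)$.

Write $y=x/\sqrt{q(x)}\in Q_1$, which is defined up to sign where $q(x)\neq 0$. In either type of chart,
$$\Omega=(1+O(r^2))\,\Omega_0,\qquad \Omega_0=u(t,0,0)\,dt\wedge\sigma=\sqrt\epsilon\,\psi\wedge y^*\sigma.\tag{2.2}$$

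### 2.2. Two model spaces

The Eguchi–Hanson metric on $Q_c$ has potential $\sqrt{|x|^2+|c|}$. Its volume form is a multiple of $\sigma\wedge\bar\sigma$, with a constant independent of $c$. Our first model is $M_1=\mathbb C\times Q_1$, with the product of a flat metric and a multiple of this metric.

Our second model is $M_2=\{q(x)=t\}\cong\mathbb C^3$. Define $r$, $\rho$ and cores on both models by setting $\epsilon=1$ above. We use the following result of Li ([Li1], in the form recalled in [Li2, §2]).

*The space $M_2$ has a complete Kähler metric, uniformly equivalent to the reference metric, whose volume form is a constant multiple of $|dt\wedge\sigma|^2$. It has a potential $\Phi_{\rm Li}$ such that, for every $\delta>-1$,*
$$\Phi_{\rm Li}=\tfrac12|t|^2+\sqrt{|x|^2+\rho}+O(\rho^{\delta}).\tag{2.3}$$

We take $\delta=-3/4$. By the maximum principle there is only one such potential, so it is $SO(3)$-invariant. We give $M_2$ a multiple of this metric. On both models $\Omega$ is a constant multiple of $dt\wedge\sigma$.

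Write either model as $\{q(x)=c(t)\}$. The *tube* over a curve in the $t$-plane is the union of the spheres $S_{c(t)}$ over it. It is special Lagrangian exactly when the curve is a trajectory of $c(t)\,dt^{\otimes2}$ of the appropriate phase. The tube over a ray from $t=0$ in $M_2$ is a smooth copy of $\mathbb R^3$, which we call a *thimble*.

### 2.3. A Liouville theorem

**Proposition 2.1.** *Let $T$ be a closed, locally integral, special Lagrangian current in $M_1$ or $M_2$. Suppose that $T$ is supported in a core, and that its mass grows polynomially in $|t|$. Then $T$ is a locally finite sum of tubes over trajectories.*

*Proof.* Let $\theta$ be the phase and $\eta=\operatorname{Im}(e^{-i\pi\theta}\Omega)$. Let $\xi_1,\xi_2,\xi_3$ generate the $SO(3)$ action, with $[\xi_1,\xi_2]=\xi_3$ and cyclically. Then $|\xi_j|\lesssim r$. Put $e=\sum|\xi_j^\perp|^2$, where $\perp$ denotes the component normal to $T$.

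The form $\alpha=\iota_{\xi_3}\omega$ is closed. The form $\kappa=\iota_{\xi_1}\iota_{\xi_2}\eta$ satisfies $d\kappa=\iota_{\xi_3}\eta$. On a special Lagrangian plane, $\alpha\wedge d\kappa$ is a fixed nonzero multiple of $|\xi_3^\perp|^2$ times the volume form. Since $\omega$ and $\eta$ vanish on the plane, the restrictions of $\alpha$ and $\kappa$ satisfy $|\alpha|\lesssim\sqrt e$ and $|\kappa|\lesssim r\sqrt e$.

Apply $T$ to $d(\chi^2\alpha\wedge\kappa)$ and sum cyclically. This gives
$$\int\chi^2e\,d\|T\|\le C\int \chi\, r|d\chi|\,e\,d\|T\|.$$
By the growth assumption we may take $\chi=\exp(-\lambda(1+|t|^2)^{3/8})$ for any $\lambda>0$. On a core $r\lesssim(1+|t|)^{1/4}$, so $r|d\chi|\lesssim\lambda\chi$. Taking $\lambda$ small gives $e=0$.

Thus the $\xi_j$ are tangent to $T$, and $T$ is invariant. The orbits in its support are isotropic and lie in the fibres $Q_{c(t)}$, so they have dimension at most 2. This forces $\operatorname{Re}x$ and $\operatorname{Im}x$ to be linearly dependent, so $x\in S_{c(t)}$. Hence $T$ is swept out by these spheres over an integral 1-current, which is closed where $c(t)\ne0$. The phase condition makes this current tangent to the trajectories. ∎

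## 3. The Ricci-flat metric

In this section we identify the blow-ups of $\omega_\epsilon$. The smallest curvature scale is $\tau$, so it will be enough to find the Kähler potential with an error much smaller than $\tau^2$.

### 3.1. Statement

Let $\omega_0$ be the Ricci-flat orbifold metric on $X_0$. Scale $\Omega$ so that its real part has comass 1 for $\omega_0$. Its comass on $X_\epsilon$ is then a constant $1+o(1)$.

Locally $X_0=\mathbb C\times\mathbb C^2/\pm1$, with $x$ quadratic in the co-ordinate $\zeta\in\mathbb C^2$ and $|x|=|\zeta|^2$. A local potential for $\omega_0$ is smooth and even in $\zeta$. It therefore has an expansion
$$\Phi=A(t)+\operatorname{Re}(B(t)\cdot x)+k(t)\,|g_tx|+\Phi_4,\tag{3.1}$$
where $k>0$, $g_t\in SO(3,\mathbb C)$, and $\Phi_4$ vanishes to fourth order in $\zeta$.

In a chart of type II we may rotate $x$, rescale $(t,x)\mapsto(\lambda^2t,\lambda x)$, and subtract a pluriharmonic function. In this way we arrange that $g_0=1$ and that $\Phi=k(0)(\frac12|t|^2+|x|)$ up to terms of third order in $(t,\zeta)$.

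**Theorem 3.1.** *There is a $\kappa>0$ such that the following hold as $\epsilon\to0$.*

*(a) The metric $\omega_\epsilon$ is uniformly equivalent to the reference metric, and $\omega_\epsilon=O(1)$.*

*(b) Take points $p_i\in X_{\epsilon_i}$ with $r(p_i)\to0$, and rescale $(t-t(p_i),\,g_{t(p_i)}x)$ so that $r(p_i)$ has order 1. If the $p_i$ lie in a core, a subsequence of the rescaled structures $(\omega_\epsilon,\Omega)$ converges smoothly on compact sets to a model. This is $M_2$ if $\rho/\tau$ is bounded, and $M_1$ if $\rho/\tau\to\infty$. If instead $r^4/\epsilon\rho\to\infty$, the limit near $p_i$ is the flat metric obtained by freezing the coefficients of $\omega_0$.*

*(c) On a core, where $|t|\gtrsim\tau$ in type II, the vector field $\partial_t$ at fixed $y$ is orthogonal to the fibres of $t$ up to an angle $\lesssim r/\rho+\tau^\kappa$.*

### 3.2. Approximation along the curve

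Extend $\Phi_4$ off the cone $q=0$ using a homogeneous retraction and a homogeneous cut-off in $x$. On $X_\epsilon$ define
$$\Phi^\sharp=A(t)+\operatorname{Re}(B(t)\cdot x)+k(t)\sqrt{|g_tx|^2+\epsilon\rho}+\Phi_4.$$
We regard these as local weights for a Hermitian metric on $\mathcal O(1)$. Away from $C$ we use any smooth extension of the weights on $X_0$.

These weights agree on overlaps up to $O(\epsilon)$. To see this, note that overlaps occur only where $\rho\approx1$. There a chart of type II becomes one of type I on rescaling $x$, and replacing $\rho$ by $|t|$ changes $\Phi^\sharp$ by $O(\epsilon)$. Split $\Phi^\sharp$ into the extension of (3.1) and the correction $k(\sqrt{|g_tx|^2+\epsilon}-|g_tx|)$.

- Two extensions of (3.1) differ, after changing the trivialization of $\mathcal O(1)$, by a function of order $|x|^2$ which vanishes on $q=0$. On $X_\epsilon$ this is $O(\epsilon)$.
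- The corrections are $O(\epsilon/r^2)$, and a change of chart alters them by a relative error $O(r^2)$.

Patch the weights by a partition of unity, and let $\tilde\omega$ be the resulting form. Define $f$ by $\tilde\omega^3=e^f c_0\, i\Omega\wedge\bar\Omega$, where $c_0$ is the constant for which $f=0$ on $X_0$.

**Lemma 3.2.** *Where $\rho\ge\tau^{3/4}$, the form $\tilde\omega$ is positive and $|f|\lesssim\epsilon/(\rho r^2)$.*

*Proof.* Patching changes the form by $O(\epsilon/r^2)$, so we may work with $\Phi^\sharp$. Where $r$ is bounded below the claim follows from smooth dependence on $\epsilon$.

Fix a point with $r$ small, and put $m=\epsilon\rho/r^4\lesssim1$. Rescale $t$ by $r$ and $x$ by $r^2$. The equation of $X_\epsilon$ becomes $q(x)=c(t)$, with $|c|\lesssim m$ and $|c'|\lesssim mr/\rho$. Use $t$ and two of the $x_j$ as co-ordinates.

Write the matrix of $i\partial\bar\partial\Phi^\sharp$ at our point as $P+R$. Here $P$ is the block-diagonal matrix of the product of $A_{t\bar t}|dt|^2$ with $k$ times the Eguchi–Hanson metric, all coefficients being frozen. The equation for $\omega_0$ along $C$ says that $P$ has exactly the volume form given by the frozen value $u(t,0,0)$.

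For $m=0$, the remainder $R$ has off-diagonal entries $\lesssim r$ and diagonal blocks $\lesssim r^2$. Now restore $m$. This changes $P$ by $\lesssim m$. Each $t$-derivative of the new terms gains a factor $r/\rho$. Replacing $|t|$ by $\rho$ in type II, and moving $\Phi_4$ off the cone, contribute $\lesssim mr^2/\rho^2$. So $R$ changes by $\lesssim mr/\rho$ off the diagonal and by $\lesssim mr^2/\rho^2$ on it. Since
$$mr/\rho=\epsilon/r^3\lesssim(\tau/\rho)^{3/4},$$
the matrix $R$ is small and $P+R$ is positive.

Off-diagonal entries enter $\log\det(P+R)-\log\det P$ only quadratically. Also $u/u(t,0,0)=1+O(r^2)$, and this ratio changes by $\lesssim mr^2+\epsilon$ when $m$ is restored. If $m$ is bounded below, these facts give $|f|\lesssim r^2/\rho^2$. If $m$ is small, they show that $f$ differs by $\lesssim mr^2/\rho^2$ from its value at the point of $X_0$ with the same co-ordinates, and that value is zero. In both cases $|f|\lesssim mr^2/\rho^2=\epsilon/(\rho r^2)$. ∎

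### 3.3. Approximation at a zero

In a chart of type II put $\Phi^\flat=k(0)\tau^2\,\Phi_{\rm Li}(t/\tau,x/\tau^2)$. This solves the volume equation with $u$ replaced by $u(0,0,0)$. By (2.3),
$$\Phi^\sharp-\Phi^\flat=A_3(t)+O(\rho r^2)+O\big(\tau^2(\tau/\rho)^{3/4}\big),$$
where $A_3$ is smooth and vanishes to third order.

Put $\rho_1=\tau^{3/4}$. Use a cut-off function of $\rho/\rho_1$ to interpolate between $\Phi^\flat$ on $\rho\le\rho_1$ and $\Phi^\sharp$ on $\rho\ge2\rho_1$. The cut-off has gradient $\lesssim\rho^{-1}$ and Hessian $\lesssim\rho^{-2}$. Thus the interpolation changes the metric by
$$\lesssim\rho+\tau^2(\tau/\rho)^{3/4}r^{-2},$$
which is small. This completes the definition of a Kähler form $\tilde\omega$ on $X_\epsilon$. By (2.3) and the proof of Lemma 3.2, it has properties (a)–(c).

**Lemma 3.3.** *The function $f$ is bounded by a positive power of $\tau$, and $\|f\|_{L^3}\lesssim\tau^{2+1/16}$.*

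*Proof.* The first claim follows from the bounds above and $r^4\gtrsim\tau^3\rho$.

The region where the weights have dyadic sizes $\rho$ and $r$ has volume $\lesssim\rho^2r^4$. Summing over $r\gtrsim(\tau^3\rho)^{1/4}$ shows that $\|r^{-2}\|_{L^3}\lesssim(\rho/\tau)^{1/2}$ on a dyadic shell of radius $\rho$. There are three contributions to $\|f\|_{L^3}$.

- By Lemma 3.2, the shells with $\rho\ge\rho_1$ contribute $\sum\tau^2(\tau/\rho)^{1/2}\lesssim\tau^{2+1/8}$.
- The error $\lesssim\rho$ on $\rho\le2\rho_1$, which includes the variation of $u$, contributes $\rho_1^3=\tau^{2+1/4}$.
- The remaining interpolation error contributes $\tau^2(\tau/\rho_1)^{1/4}=\tau^{2+1/16}$. ∎

### 3.4. Proof of Theorem 3.1

Write $\tilde\omega=\omega_\epsilon+i\partial\bar\partial v$ with $\int v\,\omega_\epsilon^3=0$, and put $\tilde\omega^3=F\omega_\epsilon^3$. Then $F$ is $e^f$ divided by its average. By Lemma 3.3 there are $p>3$ and $\kappa'>0$ with $\|F-1\|_{L^p}\lesssim\tau^{2+\kappa'}$.

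The Ricci-flat metrics on a projective smoothing of a Calabi–Yau variety, with trivial relative dualizing sheaf, have uniformly bounded diameter [RZ]. They have fixed volume, and hence uniform Sobolev and Poincaré constants. Since $\tilde\omega>0$, Yau's integration by parts gives
$$\int\big|\nabla|v|^{s/2}\big|^2\le Cs\int|v|^{s-1}|F-1|\qquad(s\ge2),$$
with norms and integrals taken for $\omega_\epsilon$. As $p>3$, Moser iteration yields
$$\sup|v|\lesssim\|F-1\|_{L^p}\lesssim\tau^{2+\kappa'}.$$

Now rescale a ball of radius $cr$ to unit size. Since $r\ge\tau$, the rescaled $v$ is $\lesssim\tau^{\kappa'}$. The rescaled $\tilde\omega$ has bounded derivatives, so $F\to1$ smoothly by interpolation. By the implicit function theorem for the Dirichlet problem, a small correction to the local potential of $\tilde\omega$ solves the volume equation of $\omega_\epsilon$ exactly.

We thus have two exact solutions which are close in $C^0$, one of them with uniform smooth bounds. Savin's theorem [Sa] concerns a smooth elliptic equation which is solved by zero and is uniformly elliptic near zero. It says that any solution which is sufficiently small in $C^0$ is small in $C^{2,\alpha}$ on a smaller ball. Apply it to the difference of our two solutions. Schauder estimates then bound all derivatives of the rescaled $v$, and by interpolation each is bounded by a positive power of $\tau$. Properties (a)–(c) therefore pass from $\tilde\omega$ to $\omega_\epsilon$. ∎

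## 4. From trajectories to special Lagrangians

In this section we prove Theorem 1.1. The submanifolds we seek are long and thin, so the linearized equation has small eigenvalues. A continuity method allows us to avoid estimating its inverse.

### 4.1. The approximate solution

Let $\ell$ have phase $\theta$. In each chart take the union over $t\in\ell$ of the spheres $g_t^{-1}S_{\epsilon h}$, where $h=1$ or $h=t$. This is smooth at a zero, where it is parameterized by a ball in $\mathbb R^3$. On overlaps the tubes differ by a normal field $O(r^2)$, and we join them by cut-off functions.

We obtain an embedded submanifold $L$ of class $\hat\ell$, lying in a core and diffeomorphic to $S^3$ or $S^1\times S^2$. By Theorem 3.1, every blow-up of $L$ is a thimble in $M_2$ or a tube over a line in $M_1$, of phase $\theta$.

Let $\pi\theta_\epsilon$ be the argument of $\int_L\Omega$, and put $\eta=\operatorname{Im}(e^{-i\pi\theta_\epsilon}\Omega)$. Then $\omega_\epsilon|_L=o(1)$ and $\eta|_L=o(1)$.

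In each chart $\Omega_0$ has phase exactly $\theta$ on the tube. By Stokes' theorem the joins alter integrals of $\Omega$ by $\lesssim r^4\lesssim\epsilon$. So (2.2) gives $|\theta_\epsilon-\theta|\lesssim\sqrt\epsilon$.

For a cross-sectional sphere $S\subset L$, let $I(S)$ be the integral of $\eta$ over the part of $L$ between $S$ and the nearer end. For a closed trajectory, start instead from a fixed cross-section $S_*$. This part has volume $\lesssim\sqrt\epsilon\rho^{3/2}$, whereas $r^3\approx(\epsilon\rho)^{3/4}$ on $S$. Hence
$$|I(S)|\lesssim\epsilon\rho^{3/2}=o(r^3).\tag{4.1}$$

**Lemma 4.1.** *There are forms $\beta_1,\beta_2=o(r)$ on $L$ with $d\beta_1=\omega_\epsilon|_L$ and $d\beta_2=\eta|_L$.*

*Proof.* Cover $L$ by a chain of pieces of diameter $\approx r$, in which only consecutive pieces meet. Each piece is a product of $S^2$ with an interval, or a ball at an end.

The cross-sections are contractible in $\mathcal X$, so $\omega_\epsilon$ has integral zero on them. It therefore has a primitive $o(r)$ on each piece. Since $H^1(S^2)=0$, consecutive primitives differ by the derivative of a function $o(r^2)$. Cutting off these functions gives $\beta_1$.

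Split $\eta|_L$ by a partition of unity which is constant on cross-sections. Pass the integral of each piece to the next one using a bump form in their overlap. By (4.1) the amounts passed are $o(r^3)$, and the process closes up because $\int_L\eta=0$. Each piece now carries a compactly supported form $o(1)$ of integral zero. This has a compactly supported primitive $o(r)$, and the sum of these primitives is $\beta_2$. ∎

Extend the $\beta_j$ to $X_\epsilon$, with support within distance $cr$ of $L$. For $s\in[0,1]$ put
$$\omega^s=\omega_\epsilon-(1-s)\,d\beta_1,\qquad \eta^s=\eta-(1-s)\,d\beta_2.$$
These closed forms differ from $\omega_\epsilon$ and $\eta$ by $o(1)$.

### 4.2. The continuity method

For a normal field $\nu$ on $L$, let $L_\nu$ be its graph. Let $\|\nu\|$ be the $C^{2,\alpha}$ norm of $\nu/r$, measured at scale $r$. The *flux* of $\nu$ through a cross-section $S$ is the integral of $\eta^s$ over the cylinder swept out by moving $S$ along $\nu$. Consider the equations
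$$\omega^s|_{L_\nu}=0,\qquad\eta^s|_{L_\nu}=0.\tag{4.2}$$
For a closed trajectory we add the condition that the flux through $S_*$ vanishes. At $s=0$ there is the solution $\nu=0$. Fix a small constant $b>0$.

**Lemma 4.2.** *For small $\epsilon$, every solution with $\|\nu\|\le b$ has $\|\nu\|<b/2$.*

*Proof.* Otherwise take solutions with $\epsilon_i\to0$, and blow up at points where the norm is at least $b/3$. The system is overdetermined elliptic, so a subsequence converges smoothly. The limit is a special Lagrangian graph over the blow-up $L_\infty$ of $L$. By Proposition 2.1 it is a tube over a trajectory.

If $L_\infty$ is a thimble, the graph is diffeomorphic to $\mathbb R^3$. It is therefore also a thimble, and so equals $L_\infty$.

Otherwise the two tubes lie over parallel lines in $M_1$. By Stokes' theorem the flux through any $S$ is $\pm sI(S)$, which is $o(r^3)$ by (4.1). So the flux between the two tubes vanishes. This flux is a nonzero multiple of the distance between the lines, and again the graph equals $L_\infty$.

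Thus the limiting normal field is zero, a contradiction. ∎

*Proof of Theorem 1.1.* Fix a small $\epsilon$, and consider the set of $s$ for which there is a solution with $\|\nu\|\le b$. It contains $0$, and it is closed by elliptic regularity.

To show that it is open we follow McLean [McL]. At a solution, a variation field $V$ corresponds to the 1-form $\alpha=\iota_V\omega^s$ on $L_\nu$. Moreover $\iota_V\eta^s=\mathsf A\alpha$, for a bundle map $\mathsf A$ close to $\pm*$. The equations take values in pairs of exact forms, and their linearization is
$$\alpha\mapsto(d\alpha,\;d\,\mathsf A\alpha).$$
The scalar operator $d\,\mathsf A\,d$ is elliptic, with image the 3-forms of integral zero. So the linearization is surjective, with kernel isomorphic to $H^1(L;\mathbb R)$.

When $L=S^1\times S^2$, a nonzero $\alpha$ in the kernel has $\int\alpha\wedge\mathsf A\alpha\neq0$. Hence the derivative $\int_{S_*}\mathsf A\alpha$ of the flux is nonzero.

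In both cases the implicit function theorem and Lemma 4.2 give openness. The solution at $s=1$ is the required $L_\epsilon$. ∎

## 5. From special Lagrangians to trajectories

Throughout this section $T_i\subset X_{\epsilon_i}$ are special Lagrangian cycles with
$$\epsilon_i\to0,\qquad \operatorname{mass}(T_i)\le\Lambda\sqrt{\epsilon_i},$$
whose phases tend to $\theta$. We pass to subsequences freely, and often omit the index $i$. We do not assume that $\phi$ is generic.

### 5.1. Confinement

Calibrated cycles are stationary. By Theorem 3.1(a) and the usual monotonicity formula,
$$\|T\|(B(p,cr))\gtrsim r^3\qquad\text{for }p\in\operatorname{supp}T.\tag{5.1}$$
In particular $r\lesssim\epsilon^{1/6}$ on the support, so $T$ lies in $N$.

**Lemma 5.1.** *The $T_i$ lie in a core.*

*Proof.* Patch the functions $k|g_tx|$ to a function $\tilde r^2$. Near a zero put $\tilde\rho^2=\frac12k(0)|t|^2+\tilde r^2$, and extend this smoothly and positively. Let
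$$G=\log\tilde r-\tfrac14\log\tilde\rho.$$
If the claim fails, then $r^4/\epsilon\rho\to\infty$ at points $p_i$ where $G$ attains its maximum on $\operatorname{supp}T_i$.

Blow up at $p_i$. The metric becomes flat. Up to a constant, $G$ becomes $\log R$ or $\log R-\frac14\log\varrho$, where $R$ is the distance to $\mathbb C\times\{0\}$ and $\varrho\ge R$ is the distance to the origin.

Consider the second case. Take a 3-plane $P$ on which $dG=0$, and put $n=|\nabla^P\log\varrho|$, so that $|\nabla^P\log R|=n/4$. The orthogonal projection onto $\mathbb C^2$ has trace at least 1 on $P$. Hence
$$\operatorname{tr}_P\operatorname{Hess}G\ \ge\ \frac1{R^2}-\frac{n^2}{8}-\frac3{4\varrho^2}+\frac{n^2}2\ \ge\ \frac1{4R^2}.$$
In the first case the trace is at least $1/R^2$.

For large $K$ and $i$, the Hessian of $e^{KG}$ therefore has positive trace on every 3-plane near $p_i$. Such a function has no local maximum on the support of a stationary 3-varifold [W]. This is a contradiction. ∎

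### 5.2. The limit measure

**Proposition 5.2.** *After passing to a subsequence, there are finite-length trajectories $\ell_1,\dots,\ell_m$ of phase $\theta$, possibly repeated, such that*
$$\epsilon_i^{-1/2}\,\varpi_*\|T_i\|\longrightarrow 2\sum_j\operatorname{length}_\phi|_{\ell_j},$$
*and $[T_i]=\sum_j\hat\ell_j$ for all large $i$.*

*Proof.* Let $\mu$ be a limit of the measures on the left. Work over a small disc $D\subset C$ containing no zero, with a branch of $\psi$ chosen. There $r\approx\epsilon^{1/4}$ and $y$ is bounded on $\operatorname{supp}T$.

The closed form $\beta=\frac12\operatorname{Re}y^*\sigma$ has integral 1 on the vanishing spheres, and $|\beta|\lesssim\epsilon^{-1/2}$. So
$$J_i(\alpha)=T_i(\varpi^*\alpha\wedge\beta)$$
defines closed 1-currents of bounded mass on $D$. Write $J_i$ as the boundary of a function $n_i$ of bounded variation.

Let $E_i=\varpi(\operatorname{supp}T_i)\cap D$. By (5.1) it is covered by $\lesssim\epsilon^{-1/4}$ discs of radius $\epsilon^{1/4}$, so its area tends to zero. For almost every segment with endpoints outside $E_i$, the slice of $T_i$ over the segment is a compact integral 2-cycle. The increment of $n_i$ along the segment is, up to sign, the integral of $\beta$ over this cycle. It is therefore an integer.

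After adding constants, the $n_i$ subconverge in $L^1$ to an integer-valued function $n$. Let $J$ be its boundary.

The form $\operatorname{Im}\sigma$ is exact on $Q_1$. Using (2.2) and integrating by parts, for a real test function $\chi$ on $D$ we get
$$\big|\epsilon^{-1/2}T_i(\chi\Omega)-2J_i(\chi\psi)\big|\lesssim\epsilon^{1/4}.$$
The calibration condition now gives
$$2J(\chi\, e^{-i\pi\theta}\psi)=\mu(\chi).$$
The imaginary part says that $n$ is constant along the trajectories of phase $\theta$. The real part says that $n$ is monotone across them, and that $\mu$ is twice the length measure on its jump set, weighted by the jumps.

The jumps are integers and $\mu$ is finite. So away from the zeroes $\mu$ has the stated form, with finitely many trajectories, each of finite length.

Next take a polygonal loop in $C$ which avoids the zeroes and along which $\psi$ is single-valued. Perturb its vertices off the $E_i$. The intersection number of $T_i$ with the tube over the loop is $\pm2$ times the sum of the increments of the $n_i$ along its edges. These integers converge to the corresponding number for $\sum\hat\ell_j$. Such tubes span $H_3(N;\mathbb Q)$, on which the intersection form is non-degenerate. So $[T_i]=\sum\hat\ell_j$ for large $i$.

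Finally, (2.1) gives $\mu(C)=2\sum\operatorname{length}(\ell_j)$, so $\mu$ has no mass at the zeroes. ∎

### 5.3. Monotonicity in the base

Let $z\in C$, and let $w$ be the primitive of $e^{-i\pi\theta}\psi$ which vanishes at $z$, regarded as a function of $t$. Thus $|w|$ is the flat distance from $z$. Define
$$\Theta_z(s)=\frac{\|T\|\{|w|<s\}}{2\sqrt\epsilon\,s}.$$
A tube over a ray from $z$ has density 1, and a tube over a line through $z$ has density 2.

Let $d$ be the flat distance from $z$ to the zeroes. When $d\ge\sqrt\epsilon$, put $\lambda=(\sqrt\epsilon/d)^{1/2}$. On a core over $z$ we then have $r/\rho\approx\lambda$, and the scale $r$ corresponds to flat distance $\approx\lambda d$. At a zero the scale $\tau$ corresponds to flat distance $\approx\sqrt\epsilon$. Fix a small $s_0>0$.

**Lemma 5.3.** *We have $\Theta_z(s)\le e^{C\delta+o(1)}\,\Theta_z(s')$ in each of the following cases:*

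*(i) $z$ is a zero, $\sqrt\epsilon\le s\le s'\le s_0$, and $\delta=(\sqrt\epsilon/s)^{1/2}$;*

*(ii) $\lambda d\le s\le s'\le\min(d/2,s_0)$, and $\delta=\lambda|\log\lambda|$.*

*Proof.* Let $E$ be the vector field $w\partial_w$ at fixed $y$. It is holomorphic, even when $z$ is a zero, since it is then a holomorphic multiple of $t\partial_t+\frac12x\partial_x$. It satisfies $d\iota_E\Omega_0=\Omega_0$. So for a decreasing cut-off function $\chi(|w|)$,
$$T(\chi\Omega_0)=-T(d\chi\wedge\iota_E\Omega_0).$$

On a Lagrangian plane $|d\chi\wedge\iota_E\Omega_0|\le|\nabla\chi|\,|E|\,|\Omega_0|$. By Theorem 3.1(c),
$$\big|\nabla|w|\big|\,|E|\le\big(1+C(r/\rho+\tau^\kappa)\big)|w|.$$
Put $M(s)=\|T\|\{|w|<s\}$. Using (2.2) and the calibration condition, and taking $\kappa\le1$, we obtain
$$M(s)\le\big(1+C(r/\rho+\tau^\kappa)\big)\,sM'(s)$$
in the sense of distributions. Here $r/\rho\lesssim(\sqrt\epsilon/s)^{1/2}$ in case (i), and $r/\rho\lesssim\lambda$ in case (ii). Integrate, noting that $\tau^\kappa\log\tau\to0$. ∎

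**Corollary 5.4.** *Every sequence of blow-ups of the $T_i$ at points of their supports subconverges to a nonzero finite sum of tubes. Every limit point of $\varpi(\operatorname{supp}T_i)$ lies on one of the $\ell_j$.*

*Proof.* The mass bound and Lemma 5.3(i) bound $\Theta$ at the zeroes. This bounds $\Theta_z(d/2)$ at nearby points $z$, and (ii) then bounds $\Theta_z$ throughout its range. The blow-ups therefore have polynomial mass growth, and they are nonzero by (5.1). Proposition 2.1 applies, and the sum is finite because its density is bounded.

Each tube has density at least 1 at infinity. Applying Lemma 5.3 from small scales to large ones shows that $\mu$ has positive density at every limit point. ∎

### 5.4. Uniqueness

**Proposition 5.5.** *Suppose that the limit in Proposition 5.2 consists of a single non-closed saddle connection $\ell$, taken once. Then $T_i=L_{\epsilon_i}$ for all large $i$.*

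*Proof.* Let $U$ be a thin disc around $\ell$ containing no other zeroes. Then $\varpi^{-1}(U)$ retracts onto the sphere $L$ of Section 4.1. By Corollary 5.4 it contains $T$, and $[T]=[L]$ there.

*Step 1: smoothness.* Let $z_0$ be an endpoint of $\ell$. The group $H_3(\varpi^{-1}(U\setminus z_0))$ is generated by the tube over a loop which starts at the other endpoint and encircles $z_0$. Its class is an even multiple of $[L]$. So $T$ meets the fibre over $z_0$, and its blow-up in $M_2$ is nonzero.

We have $\Theta_{z_0}(s_0)\to1$, so by Lemma 5.3(i) this blow-up has density at most 1 at infinity. A tube over a trajectory which misses the origin has density 2 at infinity. The blow-up is therefore one thimble, with multiplicity one. Applying Lemma 5.3(i) again,
$$\Theta_{z_0}(s)=1+o(1)\qquad\text{for }\sqrt\epsilon\ll s\le s_0.$$

Now let $z$ have distance $d$ from $z_0$, with $\sqrt\epsilon\ll d\le s_0/2$. The disc of radius $d/2$ about $z$ lies in the annulus about $z_0$ with radii $d/2$ and $3d/2$. The mass over this annulus is $2\sqrt\epsilon\, d\,(1+o(1))$, so $\Theta_z(d/2)\le2+o(1)$. For the remaining $z$, the limit measure gives the same bound at a small fixed radius. By Lemma 5.3(ii), every blow-up in $M_1$ is a single tube with multiplicity one.

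By Allard's theorem the convergence to all these blow-ups is smooth. Thus $T$ is an embedded submanifold. Each of its components represents a positive multiple of $[L]$, so $T$ is connected.

*Step 2: position.* Take $p\in T$ at flat distance $d\ge\sqrt\epsilon$ from the zeroes. By Step 1, $T$ contains a sphere $S_p$ within $o(r)$ of the vanishing sphere over $\varpi(p)$. Let $F(p)$ be the integral of $\eta$ over a 3-chain in $\varpi^{-1}(U)$ bounded by $S_p$. It is independent of the chain because $\int_L\eta=0$.

Since $\eta|_T=0$, the number $|F(p)|$ is locally constant. It vanishes near the thimbles, where $S_p$ bounds a ball in $T$. So $F=0$ everywhere.

We can also compute $F$ using the tube over a path from the nearer endpoint, together with a collar of volume $o(r^3)$. As in (4.1), this gives
$$F(p)=\pm2\sqrt\epsilon\,\operatorname{Im}w(p)+o(r^3),$$
with $w$ centred at that endpoint. Since $\sqrt\epsilon\,|dw/dt|\approx r^2$, the point $\varpi(p)$ lies within $o(r)$ of one of the three trajectories of phase $\theta$ leaving the endpoint.

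Suppose that some such points follow a trajectory other than $\ell$. By Corollary 5.4 they remain close to the endpoint, so one of them maximizes $|w|$. But near that point $T$ is close to a tube along this trajectory, on which $|w|$ can be increased. So all these points follow $\ell$.

It follows that $T$ and $L$ have the same blow-up at every point of $T$. The nearest-point projection $T\to L$ is then a covering of $S^3$, so $T$ is a graph $L_\nu$ with $\|\nu\|\to0$.

*Step 3: conclusion.* Both $T$ and $L_\epsilon$ are small graphs over $L$, and they have the same phase. In a Weinstein neighbourhood of the sphere $L_\epsilon$, the Lagrangian $T$ is the graph of an exact form $dv$. The phase condition is an elliptic equation in $dv$ and $\nabla dv$ which is satisfied by $v=0$. By the strong maximum principle $v$ is constant. ∎

## 6. Proof of the main result and examples

We now combine the two directions, and then exhibit families to which they apply.

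### 6.1. Proof of Theorem 1.2

(a) Let $\gamma=\sum\hat\ell_j$ be straight, with $|Z(\gamma)|<\Lambda$. We may replace each closed saddle connection by a closed trajectory of the same class. Since $\phi$ is generic, the $\hat\ell_j$ are positively proportional. The special Lagrangians of Theorem 1.1 therefore have exactly the same phase, and their sum is a special Lagrangian cycle of class $\gamma$. By (2.1) its volume is less than $\Lambda\sqrt\epsilon$ for small $\epsilon$. There are only finitely many $\gamma$ to consider.

Conversely, suppose that cycles of volume less than $\Lambda\sqrt{\epsilon_i}$ exist in other classes, for a sequence $\epsilon_i\to0$. By Proposition 5.2, a subsequence has a fixed straight class $\gamma$ with $|Z(\gamma)|\le\Lambda$. The choice of $\Lambda$ excludes equality, so this is a contradiction.

(b) Let $\gamma=\hat\ell$ with $\ell$ non-closed. Take an arc from an endpoint of $\ell$ to a third zero, otherwise disjoint from $\ell$. Its class has intersection number $\pm1$ with $\gamma$, so $\gamma$ is primitive. It has even intersection number with the class of any closed trajectory. By genericity, every expression of $\gamma$ as a straight class therefore consists of a single non-closed saddle connection.

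Each such saddle connection gives a sphere by Theorem 1.1, and distinct ones give distinct spheres. If other cycles of class $\gamma$ existed for a sequence $\epsilon_i\to0$, they would contradict Propositions 5.2 and 5.5. ∎

### 6.2. Intersections of a quadric and a quartic

Take homogeneous co-ordinates $(x_1,x_2,x_3,z_1,z_2,z_3)$ on $\mathbb P^5$. Let $C\subset\{x=0\}$ be a smooth plane quartic, and let $F(x,z)$ be a general quartic whose restriction to this plane defines $C$. For a conic $H(z)$ transverse to $C$, put
$$X_\epsilon=\{q(x)=\epsilon H(z),\ F(x,z)=0\}.$$
The threefold $X_0$ has transverse $A_1$ singularities along $C$ and is smooth elsewhere. This degeneration is familiar from the physics literature [KMP].

By adjunction $\omega_C=\mathcal O_C(1)$, and the residue formula for $\Omega$ identifies $\phi$ with a constant multiple of $H|_C$. Every quadratic differential with simple zeroes on a non-hyperelliptic curve of genus 3 arises in this way. So Theorem 1.2 applies for almost every $(C,H)$, with $\hat H(\phi)$ of rank 12.

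For almost every differential, the number of non-closed saddle connections of length at most $\Lambda/2$ is asymptotic to a positive multiple of $\Lambda^2$ [EM, MZ]. Letting first $\epsilon\to0$ and then $\Lambda\to\infty$, the number of spheres in Theorem 1.2(b) obeys the same law. In particular, Ricci-flat threefolds in this one deformation class contain arbitrarily many embedded special Lagrangian spheres.

## References

[BS] T. Bridgeland and I. Smith, *Quadratic differentials as stability conditions*, Publ. Math. IHÉS 121 (2015).

[CL] S.-K. Chiu and Y.-S. Lin, *Special Lagrangian submanifolds in K3-fibered Calabi–Yau 3-folds*, arXiv:2410.17662.

[CR] R. Conlon and F. Rochon, *New examples of complete Calabi–Yau metrics on $\mathbb C^n$ for $n\ge3$*, Ann. Sci. ÉNS 54 (2021).

[CS] S.-K. Chiu and G. Székelyhidi, *Higher regularity for singular Kähler metrics*, Duke Math. J. 172 (2023).

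[DS] S. Donaldson and C. Scaduto, *Associative submanifolds and gradient cycles*, Surv. Differ. Geom. 24 (2022).

[EM] A. Eskin and H. Masur, *Asymptotic formulas on flat surfaces*, Ergodic Theory Dynam. Systems 21 (2001).

[H] F. Haiden, *3-d Calabi–Yau categories for Teichmüller theory*, Duke Math. J. 173 (2024).

[HS] H.-J. Hein and S. Sun, *Calabi–Yau manifolds with isolated conical singularities*, Publ. Math. IHÉS 126 (2017).

[J1] D. Joyce, *On counting special Lagrangian homology 3-spheres*, Contemp. Math. 314 (2002).

[J2] D. Joyce, *Conjectures on Bridgeland stability for Fukaya categories of Calabi–Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow*, EMS Surv. Math. Sci. 2 (2015).

[JK] D. Joyce and S. Karigiannis, *A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi–Hanson spaces*, J. Differential Geom. 117 (2021).

[KLMVW] A. Klemm, W. Lerche, P. Mayr, C. Vafa and N. Warner, *Self-dual strings and $N=2$ supersymmetric field theory*, Nuclear Phys. B 477 (1996).

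[KMP] S. Katz, D. Morrison and M. R. Plesser, *Enhanced gauge symmetry in type II string theory*, Nuclear Phys. B 477 (1996).

[Li1] Y. Li, *A new complete Calabi–Yau metric on $\mathbb C^3$*, Invent. Math. 217 (2019).

[Li2] Y. Li, *A gluing construction of collapsing Calabi–Yau metrics on K3 fibred 3-folds*, Geom. Funct. Anal. 29 (2019).

[Li3] Y. Li, *Thomas–Yau conjecture and holomorphic curves*, arXiv:2203.01467.

[LO] J. Lotay and G. Oliveira, *Special Lagrangians, Lagrangian mean curvature flow and the Gibbons–Hawking ansatz*, J. Differential Geom. 126 (2024).

[McL] R. McLean, *Deformations of calibrated submanifolds*, Comm. Anal. Geom. 6 (1998).

[MZ] H. Masur and A. Zorich, *Multiple saddle connections on flat surfaces and the principal boundary of the moduli spaces of quadratic differentials*, Geom. Funct. Anal. 18 (2008).

[RZ] X. Rong and Y. Zhang, *Continuity of extremal transitions and flops for Calabi–Yau manifolds*, J. Differential Geom. 89 (2011).

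[Sa] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).

[Si] L. Simon, *Lectures on geometric measure theory*, Australian National University, 1983.

[St] J. Stoppa, *A Thomas–Yau–Joyce result for Lagrangian spheres in K3 surfaces*, arXiv:2609.39554.

[Sz] G. Székelyhidi, *Degenerations of $\mathbb C^n$ and Calabi–Yau metrics*, Duke Math. J. 168 (2019).

[TY] R. Thomas and S.-T. Yau, *Special Lagrangians, stable bundles and mean curvature flow*, Comm. Anal. Geom. 10 (2002).

[W] B. White, *The maximum principle for minimal varieties of arbitrary codimension*, Comm. Anal. Geom. 18 (2010).
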